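\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\rb}{\bar\rho}
\newcommand{\Lb}{\bar\Lambda}
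\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Iwasawa main conjectures at the prime $2$]{The Iwasawa main conjectures for modular forms that are non-ordinary at $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the signed Iwasawa main conjectures and Kato's main conjecture at $p=2$ for non-ordinary newforms of weight $2$, trivial character and any odd level. The Hecke field is arbitrary and the equalities are integral. The one case left out is that of a residual representation cutting out a totally real non-solvable field. In place of Eisenstein congruences, the proof uses a fixed point formula modulo $2$ on definite quaternion algebras. We also show that both of Sprung's $p$-adic $L$-functions are nonzero for every $p$, and we deduce the $2$-part of the Birch and Swinnerton-Dyer formula for these newforms in analytic rank $0$.
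\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $f\in S_2(\Gamma_0(N_f))$ be a newform and $p\nmid N_f$ a prime. Fix an isomorphism $\mathbf{C}\simeq\overline{\bQ}_p$ and a finite extension $L/\bQ_p$ containing the coefficients of $f$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\bF$. Assume that $f$ is non-ordinary, that is, $a:=a_p(f)\in\varpi\cO$. Let $V_f$ be the Galois representation of $f$ with cyclotomic determinant, $T_f$ a stable lattice, $A_f=V_f/T_f$ and $\rb_f=T_f/\varpi$. Let $\Gamma$ be the Galois group of the cyclotomic $\bZ_p$-extension $\bQ_\infty/\bQ$, and $\Lambda=\cO[[\Gamma]]=\cO[[X]]$.

The work of Pollack \cite{Po}, Kobayashi \cite{Ko} and Sprung \cite{Sp1,Sp2} leads to two $p$-adic $L$-functions $L^\sharp(f),L^\flat(f)\in\Lambda$ and two Coleman maps
\[
\Col^\sharp,\ \Col^\flat:H^1(\bQ_p,T_f\otimes\Lambda)\longrightarrow\Lambda .
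\]
We give the definitions that we need in \S\ref{sec:prelim}. Let $X^\bullet(f)$ be the Pontrjagin dual of the group of classes in $H^1(\bQ_\infty,A_f)$ that are orthogonal to $\ker\Col^\bullet$ at $p$ and trivial at all other places, the real ones included.

\begin{conj}\label{conj}
For each $\bullet\in\{\sharp,\flat\}$ the module $X^\bullet(f)$ is $\Lambda$-torsion, and
\[
\Char_\Lambda(X^\bullet(f))\cdot\Char_\Lambda(\coker\Col^\bullet)=(L^\bullet(f)).
\]
\end{conj}

Conjectures of this shape are due to Kobayashi, Sprung and Lei--Loeffler--Zerbes \cite{LLZ}. When $L^\bullet(f)\neq0$ they reformulate Kato's main conjecture \cite[Conj.~12.10]{Ka}. Theorem~A of Castella--\c{C}iperiani--Skinner--Sprung \cite{CCSS} treats $p>2$, square-free $N_f$, and the signs whose $p$-adic $L$-function is nonzero. For later work at odd primes see Burungale--Skinner--Tian--Wan \cite{BSTW}, Castella--Liu--Wan \cite{CLW} and Fouquet--Wan \cite{FW}. All of these rest on Eisenstein congruences on ${\rm GU}(3,1)$ and exclude $p=2$.

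At $p=2$, Kato proved one divisibility after inverting $2$, and Burungale--Tian \cite{BT1} proved the equality for CM forms, again after inverting $2$. The other results known to us concern elliptic curves: see \cite{KO,Ad} for the signed theory, \cite{BT2} for Kato's conjecture at the augmentation ideal, and \cite{OA} for the Birch and Swinnerton-Dyer formula. Our main result is the following, in which $c$ denotes complex conjugation.

\begin{ThmA}
Let $p=2$, and let $f\in S_2(\Gamma_0(N_f))$ be a newform of odd level that is non-ordinary at $2$. Assume that
\begin{equation}\label{H}
\text{$\rb_f(c)\neq1$, or $\rb_f$ has solvable image.}\tag{H}
\end{equation}
Then Conjecture~\ref{conj} holds for both signs, and Kato's main conjecture \cite[Conj.~12.10]{Ka} holds for $f$ over $\bQ(\mu_{2^\infty})$.
\end{ThmA}

\begin{rem}\label{rem:intro}
\begin{enumerate}
\item For $p=2$ the map $\Col^\flat$ is surjective and $\Col^\sharp$ has image $(X,a^2-a-4)$. So the theorem says that $L^\bullet(f)$ generates $\Char_\Lambda X^\bullet(f)$, except that $L^\sharp(f)$ must be divided by $X$ when $a^2-a-4=0$.
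\item We have not been able to remove \eqref{H}, which fails exactly when $\rb_f$ cuts out a totally real non-solvable field. In that case we prove only that $X^\bullet(f)$ is torsion, and that the left side in Conjecture~\ref{conj} divides the right side in $\Lambda$ and has the same $\mu$-invariant. The obstacle is described in Remark~\ref{rem:H}.
\end{enumerate}
\end{rem}

Theorem~A has no non-vanishing hypothesis because of the next result, which was conjectured by Sprung. The case $a=0$ is due to Pollack.

\begin{ThmB}
Let $p\nmid N_f$ be any non-ordinary prime for $f$. Then $L^\sharp(f)$ and $L^\flat(f)$ are both nonzero.
\end{ThmB}

This concerns Sprung's normalization of the signs. We make no claim for the normalizations defined by bases of Wach modules.

\subsection{Outline of the proofs}

Theorem~B follows from the functional equation, read modulo $X^2$.

For Theorem~A, let $u_f$ be the quotient of the two sides of the conjecture. In \S\ref{sec:cyc} we show that Kato's Euler system is nonzero modulo $\varpi$. It follows that $u_f\in\Lambda$ and, by the method of Greenberg--Vatsal \cite{GV}, that it is enough to treat one form $g$ congruent to $f$, together with one imaginary quadratic twist of $g$.

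We find $g$ in \S\ref{sec:def} by raising the level so as to shrink a Selmer group, as in \cite{BD,LL}. The prime $2$ then helps in two ways. First, the quotient of $\ad^0\rb$ by the scalars is the Frobenius twist of $\rb$, a fact also exploited by Dummigan \cite{Du}. So a small Selmer group for $\rb$ gives a Hecke algebra with a small tangent space, and Brochard's freeness criterion \cite{Br} determines its structure. Second, for a form $\varphi$ on a definite quaternion algebra, $\langle\varphi,T(n)\varphi\rangle$ is congruent modulo $2$ to the square of a sum of values of $\varphi$ at Gross points. This is an instance of Smith theory; compare \cite{TV}, and see \cite{KK,Ma} for related parity phenomena. Together these facts give the exact valuation of a toric period, and hence an upper bound for the valuation of $L(g/K,1)$, for a suitable imaginary quadratic field $K$.

In \S\ref{sec:main} we obtain the matching lower bound for the Selmer group from congruences modulo $2$ with forms of root number $-1$.

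\subsection{Application to the $2$-part of the BSD formula}

Let $\Sel(\bQ,A_f)$ be the Bloch--Kato Selmer group and $\Omega_f^+$ the period of \S\ref{ss:Lp}. For an elliptic curve, $2\Omega_f^+$ is the real period and $\#H^1_{\rm ur}(\bQ_\ell,A_f)$ is the Tamagawa number, up to $2$-adic units.

\begin{ThmC}
Let $f$ be as in Theorem~A. Then $\Sel(\bQ,A_f)$ is finite if and only if $L(f,1)\neq0$, and in that case
\[
\#\Bigl(\cO\Big/\frac{L(f,1)}{2\Omega_f^+}\Bigr)=\#\Sel(\bQ,A_f)\cdot\prod_{\ell\mid N_f}\#H^1_{\rm ur}(\bQ_\ell,A_f).
\]
\end{ThmC}

\emph{Notations.} We enlarge $L$ whenever convenient. Outside \S\ref{ss:Lp} we take $p=2$, and normalize valuations and lengths of $\cO$-modules by $\ord(2)=\len(\cO/2)=1$. We write $G_S$ for the Galois group of the maximal extension of $\bQ$ unramified outside $S\cup\{\infty\}$. Galois groups act on $\Lambda$ through the inverse of the tautological character, and $\bT=T\otimes\Lambda$ for a lattice $T$. Let $\fc_f\subset\cO$ be the ideal generated by the entries of $c-1$ on $T_f$. Writing $c=\mat{1}{*}{0}{-1}$, one sees that $H^1(\bR,T_f)\simeq H^2(\bR,T_f)\simeq\cO/\fc_f$, and that the sum of the two eigenspaces of $c$ has colength $1-\ord\fc_f$ in $T_f$.

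\section{Preliminaries}\label{sec:prelim}

\subsection{Signed $p$-adic $L$-functions}\label{ss:Lp}

Let $R$ be a finite flat local $\bZ_p$-algebra, $a\in\fm_R$, and $\Lambda_R=R[[\Gamma]]$. Put $\omega_n=(1+X)^{p^n}-1$, $\Phi_n=\omega_n/\omega_{n-1}$ and $C_n=\mat{a}{1}{-\Phi_n}{0}$. Let $\cQ$ be the module of sequences $\theta_n\in\Lambda_R/\omega_n$ $(n\geq0)$ such that
\[
\theta_{n+1}\equiv a\theta_n-\Phi_n\theta_{n-1}\pmod{\omega_n}\qquad(n\geq1).
\]
For $(x_1,x_0)\in\Lambda_R^2$ define $(x_{n+1},x_n)=(x_1,x_0)C_1\cdots C_n$.

\begin{lem}[Sprung]\label{lem:Q}
The map $(x_1,x_0)\mapsto(x_n\bmod\omega_n)_n$ is an isomorphism $\Lambda_R^2\simeq\cQ$.
\end{lem}

\begin{proof}
The matrix $C_1\cdots C_n$ has determinant $\omega_n/X$ and tends to $0$. An element of the kernel lies in $\Lambda_R^2\adj(C_1\cdots C_n)$ for all $n$, so it vanishes. The vector $(\omega_nh,0)(C_1\cdots C_n)^{-1}$ is integral, and has $x_k\equiv0\bmod\omega_k$ for $k\leq n$ and $x_{n+1}=\omega_nh$. Surjectivity follows by successive approximation.
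\end{proof}

Let $f$ be a normalized eigenform of level $N'$ prime to $p$, non-ordinary at $p$. Write $\omega_f=2\pi if(z)\,dz=\Omega_f^+\delta^++\Omega_f^-\delta^-$, where $\delta^\pm$ generates the $\pm$-eigenspace of $c$ on the $f$-eigenspace of $H^1(X_0(N'),\cO)$. Put $[r]=\delta^+(\{r,\infty\})$, which is integral because $\rb_f$ is irreducible. Let $m_n=p^{n+1}$ for odd $p$, and $m_n=2^{n+2}$ for $p=2$. The Mazur--Tate elements \cite{MT}
\[
\theta_n(f)=\sum_{b\in(\bZ/m_n)^\times/\pm1}[b/m_n]\,\sigma_b\in\Lambda/\omega_n
\]
form an element $\theta(f)\in\cQ$. We define $(L^\sharp(f),L^\flat(f))$ to be the corresponding pair $(x_1,x_0)$. For $p=2$ and a character $\chi$ of $\Gamma$ of order $2^n>1$ we have, up to a fixed sign,
\begin{equation}\label{eq:interp}
\chi(\theta_n(f))=\tau(\chi)\frac{L(f,\bar\chi,1)}{2\Omega_f^+},\qquad
L^\flat(f)(0)=(a^2-2a-1)\frac{L(f,1)}{2\Omega_f^+}.
\end{equation}

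\begin{proof}[Proof of Theorem~B]
By Rohrlich \cite{Ro}, $\theta_n(f)\neq0$ for all large $n$. If $a=0$, then $x_n$ is a multiple of $x_0$ or $x_1$ according to the parity of $n$, and we are done. Let $a\neq0$.

Put $C=\mat{a}{1}{-p}{0}$ and $C'=pC^{-1}=\mat{0}{-1}{p}{a}$. Both are topologically nilpotent. Since $\Phi_k\equiv p+\frac{p-1}{2}p^kX\bmod X^2$, we have modulo $X^2$
\[
\lim_nC_1\cdots C_nC^{-n}=1+\tfrac{p-1}{2}XE,\qquad E=\sum_{j\geq0}C^j\mat{0}{0}{0}{1}C'^j .
\]
Consider the map $\cQ\to(L[X]/X^2)^2$ sending $\theta$ to $\lim(\theta_{n+1},\theta_n)C^{-n}$. It does not depend on the lifts of the $\theta_n$ to $\Lambda$, because $\omega_nC^{-n}\equiv XC'^n$. Hence it commutes with the involution $\iota$ induced by inversion on $\Gamma$, which acts on the target by $X\mapsto-X$.

The functional equation says that $\iota\theta(f)$ is a unit multiple of $\theta(f)$. If one coordinate of $\theta(f)$ vanished, a coordinate axis of $\Lambda^2\simeq\cQ$ would be $\iota$-stable. Then an off-diagonal entry of $E=\mat{s}{t}{u}{w}$ would vanish. But the identity $E=\mat{0}{0}{0}{1}+CEC'$ reads
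\[
s=p(at+w),\quad t=a(at+w)-as-u,\quad u=-p^2t,\quad w=1+ps-pat.
\]
If $tu=0$, then $t=u=0$, $s=pw$ and $a(1-p)w=0$. So $s=w=0$, contradicting the last equation.
\end{proof}

\subsection{Formal groups}

From now on $p=2$. Define $b_k\in R[1/2]$ by $b_{-1}=0$, $b_0=1$ and $2b_k=ab_{k-1}-b_{k-2}$. Let $M$ be an $R$-module that is finite free over $\bZ_2$, and choose a basis. By Honda \cite[\S2]{Ho}, the series $\sum_kb_kt^{2^k}$, with powers taken coordinatewise, is the logarithm of a formal group $\fF_M$ over $\bZ_2$ with Lie algebra $M$. It has type $2-aF+F^2$ and height $2\operatorname{rank}M$. It is determined by its type and is functorial in $M$.

\begin{lem}\label{lem:local}
There is a free $\bZ_2[[\mathbf a]]$-module $T^{\rm u}$ of rank two with an action of $G_{\bQ_2}$ such that, for all $(R,a)$, the Tate module of $\fF_R$ is $T_R=T^{\rm u}\otimes_{\mathbf a\mapsto a}R$. Moreover:
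\begin{enumerate}
\item The residual representation has image ${\rm GL}_2(\bF_2)$, and inertia acts with order $3$.
\item The class $\xi_2\in H^1(\bQ_2,\ad)$ of the deformation $T^{\rm u}/(2,\mathbf a^2)$ does not come from the scalar matrices.
\end{enumerate}
\end{lem}

\begin{proof}
The functor $M\mapsto\fF_M$ is exact, since it is exact on Lie algebras. So is its composite with the Tate module, which is therefore $M\mapsto T_R\otimes_RM$. Taking $M=\fm_R$ gives ${\rm Tor}_2^R(T_R,R/\fm_R)=0$, so $T_R$ is free by the Auslander--Buchsbaum formula. Define $T^{\rm u}$ as the limit over the finite flat quotients of $\bZ_2[[\mathbf a]]$. Part (1) is the usual description of the $2$-torsion of a one-dimensional formal group of height two over $\bZ_2$.

For (2), take $R=\bZ_2[a]/(a^2)$ with basis $1,a$. The logarithm is $(l_0(t_0),\,l_0(t_1)+l_1(t_0))$, where
\[
l_0(t)=t-t^4/2+t^{16}/4-\cdots,\qquad l_1(t)=t^2/2-t^8/2+\cdots.
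\]
Let $t_0$ be a point of order $2$ of the group with logarithm $l_0$, so that $\ord t_0=1/3$. The Newton polygon gives a root $t_1$ of $l_0(t_1)+l_1(t_0)$ with $\ord t_1=1/6$. Then $2(t_0,t_1)=(0,y)$ with $y$ torsion. We have $[2]=aF-F^2$ on the special fibre and $[a](t_0,t_1)=(0,t_0)$, so $\ord y\geq2/3$. Nonzero torsion points have valuation at most $1/3$, so $y=0$.

The equation for $t_1$ gives $\ord(t_1^4-t_0^2)=7/6$. The two factors $t_1^2\pm t_0$ differ by an element of valuation $4/3$, so both have valuation $7/12$. Hence inertia acts on $T_R/2$ with order divisible by $12$. If $\xi_2$ came from the scalars, this order would divide $6$.
\end{proof}

\subsection{Signed Coleman maps}\label{ss:Col}

We follow the construction of \cite{Ko,Sp1}. Let $k_n=\bQ_2(\eta_n)$, where $\eta_n=\zeta_{2^{n+2}}+\zeta_{2^{n+2}}^{-1}$, with $\eta_n=2$ for $n\leq-2$. The series $l(t)=\sum_kb_k((1+t)^{2^k}-1)$ has integral derivative and satisfies $(2-a\phi+\phi^2)l=2t$, where $\phi(t)=t^2+2t$. On series with integral derivative, $\phi$ agrees with $t\mapsto t^2$ modulo $2$. So $l$ has type $2-aF+F^2$, and is the logarithm of a point of $\fF_R$ over $\bZ_2[[t]]$ by \cite[\S2]{Ho}.

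The logarithm is injective on $\fF_R(k_n)$ by Lemma~\ref{lem:local}(1). It maps $\fF_R(\bQ_2)$ onto $2R$, because $\log(2t)\equiv2t\bmod2\fm_R$. Evaluate the point above at $t=\zeta_{2^{n+2}}-1$, take the trace to $k_n$, and add a point of $\fF_R(\bQ_2)$. This gives $d_n\in\fF_R(k_n)$, compatible with change of $R$, with
\[
\log d_n=\frac4{3-a}+\sum_{k\geq0}b_k(\eta_{n-k}-2).
\]
Comparing logarithms, we find ${\rm Tr}\,d_{n+1}=ad_n-d_{n-1}$ for $n\geq1$, and
\begin{equation}\label{eq:d0}
\log d_0=\frac{2(a^2-2a-1)}{3-a},\qquad{\rm Tr}\,d_1=\frac{(a-1)(a^2-a-4)}{a^2-2a-1}\,d_0 .
\end{equation}

In our applications $T_R$ has cyclotomic determinant, and we fix an isomorphism $T_R\simeq T_R^*(1)$. For $z=(z_n)\in H^1(\bQ_2,\bT_R)$, the local Tate pairing gives elements $\sum_{\sigma\in{\rm Gal}(k_n/\bQ_2)}(d_n^\sigma,z_n)\sigma$, which form an element $\Col(z)\in\cQ$. Its coordinates $(x_1,x_0)$ are by definition $(\Col^\sharp(z),\Col^\flat(z))$. By Lemma~\ref{lem:local}(1), the complex $R\Gamma(\bQ_2,\bT_R)$ is a free module of rank two placed in degree $1$, and this module surjects onto each $H^1(k_n,T_R)$.

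\begin{prop}\label{prop:image}
The map $\Col^\flat$ is surjective, and $\Col^\sharp$ has image $(X,a^2-a-4)$.
\end{prop}

\begin{proof}
For $(R,a)=(\bZ_2,0)$, the numbers $\log d_0=-2/3$ and $\log d_1=\sqrt2+4/3$ span $\sqrt2\,\bZ_2[\sqrt2]$, which contains $\log\fF_R(k_1)$. So $d_0,d_1$ form a basis of $\fF_R(k_1)$. Their images in $H^1(k_1,T_R/\fm_R)$ do not depend on $(R,a)$, and are therefore always independent. Hence $(d_0,z_1)$ and $(d_1,z_1)$ can be prescribed freely. This gives the first claim. The values $0$ and $1$ make $\Col^\sharp(z)$ a unit multiple of $X$, and the second claim now follows from \eqref{eq:d0}.
\end{proof}

\subsection{Modular symbols}\label{ss:MS}

Let $N'$ be odd, and let $\TT$ be the full Hecke algebra of $S_2(\Gamma_0(N'),\cO)$, localized at a maximal ideal $\fm$ containing $T(2)$. The $\fm$-part of $J_0(N')[2^\infty]\otimes\cO$ is connected. Its Lie algebra is $\TT$ by the $q$-expansion principle, and it has type $2-T(2)F+F^2$ by the Eichler--Shimura relation and \cite[\S4]{Ho}. So it is $\fF_\TT$, and
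\begin{equation}\label{eq:H}
H:=H_1(X_0(N'),\cO)_\fm\simeq T^{\rm u}\otimes_{\mathbf a\mapsto T(2)}\TT\quad\text{as $\TT[G_{\bQ_2}]$-modules.}
\end{equation}
In particular $H$ is free of rank two and $\fm$ is not Eisenstein, so modular symbols define elements of $H$. For an eigenform $f:\TT\to\cO$ we take $T_f=H\otimes_f\cO$. The logarithm of $\fF_\cO$ is then the one attached to $\omega_f$.

Generation statements like the next one have been studied by Kim and Sun \cite{KS}.

\begin{lem}\label{lem:MS}
The symbols $\{r,\infty\}$ with $r\in\bZ[1/2]$ generate $H$ over $\cO$. Moreover $\theta(f)\notin\varpi\cQ$ for every eigenform $f:\TT\to\cO$.
\end{lem}

\begin{proof}
Let $\delta:H\to\bF$ kill these symbols. Let $\mathcal G$ be the group of matrices in ${\rm GL}_2^+(\bZ[1/2])$ that are upper triangular modulo $N'$. Each element of $\mathcal G$ is an element of $\Gamma_0(N')$ times an upper triangular matrix, so $\delta$ kills the $\mathcal G$-module of divisors generated by $\{0,\infty\}$. The $\gamma\in\mathcal G$ for which $\{\gamma\infty,\infty\}$ lies in this module form a subgroup. It contains all upper and all lower unipotent elements of $\mathcal G$, so it contains $\Gamma_1(N')$ by Vaserstein's theorem \cite{Va}. Thus $\delta$ kills the image of $H_1(X_1(N'),\cO)$. The cokernel of that map is Eisenstein, so $\delta=0$.

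If $\theta(f)\in\varpi\cQ$, then $[b/2^k]\equiv0\bmod\varpi$ for odd $b$ and $k\geq2$. The relation $a[r]=[2r]+[r/2]+[(r+1)/2]$ for $r=1/4$ and $r=1/2$ gives $[1/2]\equiv[0]\equiv0$. So $\delta^+\equiv0$, a contradiction.
\end{proof}

\section{Cyclotomic Iwasawa theory}\label{sec:cyc}

Fix $\rb=\rb_f$, and let $N$ be its conductor away from $2$. It is absolutely irreducible with trivial determinant. By Dickson's classification, its image is either ${\rm SL}_2(\bF_0)$ with $\#\bF_0\geq4$, or dihedral of order twice an odd number. In the second case $\rb$ is induced from a quadratic field $K_0$, in which $2$ is inert. In both cases, restriction to $\bQ(\mu_m)$ does not change the image if $(m,N)=1$. For $\ell\mid N$, either $\ell\,\Vert\,N$ and $\rb(G_{\bQ_\ell})$ is a $2$-group, or $\ell^2\mid N$ and $\rb^{I_\ell}=0$.

Let $\cF$ be the set of newforms of weight $2$, trivial character and odd level with residual representation $\rb$. They are all non-ordinary at $2$, and $\cF$ is stable under quadratic twists of odd conductor. In this section $f$ varies in $\cF$.

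\subsection{Zeta elements}

Let $S$ be a finite set of primes containing those dividing $6N$. Put $N_S=\prod_{\ell\in S,\,\ell\neq2}\ell^{\max(2,\ord_\ell N)}$. Take $\TT$ and $H$ at level $N_S$, for the ideal $\fm$ attached to $\rb$ and containing all $U_\ell$. Swan conductors are preserved by reduction, and the nonzero eigenvalues of $U_\ell$ are units. Hence $\TT$ is reduced, and its points are the depletions $f^S=\sum_{(n,N_S)=1}a_n(f)q^n$ of the $f\in\cF$ unramified outside $S$.

Let $P_\ell(f)\in\Lambda$ be the Euler factor, equal to $1-a_\ell\ell^{-1}\sigma_\ell^{-1}+\ell^{-1}\sigma_\ell^{-2}$ at good $\ell$, and let $P_S(f)$ be the product over odd $\ell\in S$. Each $P_\ell(f)$ is nonzero modulo $\varpi$ and generates $\Char H^2(\bQ_\ell,\bT_f)$. By Lemma~\ref{lem:MS}, $\theta(f^S)$ is a unit multiple of $P_S(f)\theta(f)$.

Choose a power $A>1$ of $2$ such that the symbols $\{b/A,\infty\}$ generate $H$, and an integer $t>1$ with $t\equiv1\bmod AN_S$. Put $h=(t^2-t\sigma_t)^2$; its image in $\Lambda$ is nonzero modulo $\varpi$. Let $\ell$ be $1$ or a prime $\equiv1\bmod4$ not dividing $tN_S$, and let $m=2^k\ell$ with $k\geq2$. We push Kato's classes \cite[(8.1.2)]{Ka}, with both auxiliary integers equal to $t$, along
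\[
H^1(Y_1(N_S),\cO)(1)=H_1(X_1(N_S),{\rm cusps};\cO)\longrightarrow H .
\]
This attaches to each linear combination $\gamma$ of the $\{b/A,\infty\}$ a class $z_m(\gamma)\in H^1(\bQ(\mu_m),H)$, unramified outside $S$ and $\ell$. By \cite[Prop.~8.10, Thms.~5.6 and 9.6]{Ka}:

\begin{itemize}
\item[(a)] The classes are norm compatible in $k$, and corestriction from $2^k\ell$ to $2^k$ introduces the factor $P_\ell$.
\item[(b)] Let $\delta$ be the image of $\gamma$ under $H\to T_f\simeq T_f^*$, a map which anticommutes with $c$. Write $x\,\omega_f$ for the $f$-component of $\exp^*z_m(\gamma)$. If $\chi$ is a character modulo $m$ with $\chi(-1)=\pm1$, then
\[
\sum_{b\in(\bZ/m)^\times}\chi(b)\sigma_b(x)\cdot\Omega^\pm\delta^\pm=\bar\chi(h)\,L(f^S,\chi,1)\cdot\frac{\delta\pm c\delta}2 .
\]
Here $\omega_f$ and the periods are those of $f^S$.
\end{itemize}

A norm compatible system is determined by its dual exponentials. Indeed, Iwasawa cohomology is torsion-free here, and $H^1_f(\bQ,V_f\otimes\chi)=0$ for almost all $\chi$ by \cite{Ro} and \cite[Thm.~14.2]{Ka}. So (b) shows that $z_m$ is a well-defined $\TT$-linear map on $H$, and that $z_m(c\gamma)=-\sigma_{-1}z_m(\gamma)$.

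Let $\sigma\in G_\bQ$ act on $\mathcal E={\rm End}_\TT(H)$ by $\alpha\mapsto\sigma\circ\alpha$ if $\sigma$ fixes $\sqrt{-1}$, and by $\alpha\mapsto-\sigma\circ\alpha\circ c$ otherwise. Then $z_m\in H^1(\bQ(\mu_m),\mathcal E)$ is fixed by $c$, so it descends uniquely to the real subfield. With $\Delta_\ell={\rm Gal}(\bQ(\sqrt\ell)/\bQ)$, we obtain classes
\[
z\in H^1(G_S,\mathcal E\otimes\Lambda),\qquad z_\ell\in H^1(G_{S\cup\{\ell\}},\mathcal E\otimes\Lambda[\Delta_\ell]),
\]
where $z_\ell$ maps to $P_\ell z$. The cocycle relation for $c^2=1$ shows that
\begin{equation}\label{eq:commute}
\text{the values at $c$ of cocycles representing $z$ and $z_\ell$ commute with $c$.}
\end{equation}

Put $T_{f,+}=T_f$ and $T_{f,-}=T_f\otimes\chi_{-4}$. Let $\gamma^\pm$ generate the $(-1)$-eigenspace of $c$ on $T_{f,\pm}$, and let $e_f^\pm\in\rb$ be its reduction. Twisting $f$ by an odd quadratic character, such as $\chi_{-3}$, interchanges the lines $\bF e_f^+$ and $\bF e_f^-$. Evaluating $z$ at $\gamma^\pm$ gives $z_f^\pm\in H^1(G_S,\bT_{f,\pm})$. This module has rank one \cite[Thm.~12.4]{Ka}, and is free because $\rb$ is irreducible.

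The Tate pairing is the trace of $\log\cdot\exp^*$, and $\sum_\sigma\chi(\sigma)\log d_n^\sigma=\tau(\chi)$ for $\chi$ of order $2^n>1$. Descent to the real subfield halves the sum in (b). Comparing with \eqref{eq:interp}, and using that $\cQ$ has no $X$-torsion, we find that up to a unit
\begin{equation}\label{eq:ERL}
\Col(z_f^+)=h\,P_S(f)\,\theta(f).
\end{equation}

Let $Y_f^\pm$ be the kernel of the surjection $H^2(G_S,\bT_{f,\pm})\to H^2(\bR,\bT_{f,\pm})$. It is torsion by \cite[Thm.~12.4]{Ka}. Define $u_f^\pm\in{\rm Frac}\,\Lambda$, up to a unit, by
\begin{equation}\label{eq:u}
\Char\bigl(H^1(G_S,\bT_{f,\pm})/\Lambda z_f^\pm\bigr)=u_f^\pm\cdot h\cdot\Char Y_f^\pm .
\end{equation}
The Euler factors at $S$ occur on both sides. So, up to powers of $\varpi$, the $u_f^\pm$ are the quotients of the two sides of Kato's conjecture on the two components of $\cO[[\bZ_2^\times]][1/2]$. In particular $u_f^\pm\in\Lambda[1/2]$ by \cite[Thm.~12.5(3)]{Ka}. If $f$ has CM, then $u_f^\pm\in\Lambda[1/2]^\times$ by \cite[Thm.~2.6]{BT1}.

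\subsection{The Euler system modulo $\varpi$}

Put $\Lb=\bF[[X]]$, $\bar\bT=\rb\otimes\Lb$ and $\mathsf H=H^1(G_S,\bar\bT)$, a free $\Lb$-module. Let $\bar Y$ be the kernel of $H^2(G_S,\bar\bT)\to H^2(\bR,\bar\bT)$. For $e\in\bar\bT$ fixed by $c$, reduction modulo $\fm$ and evaluation at $e$ give classes $\bar z(e)\in\mathsf H$ and $\bar z_\ell(e)$, linear in $e$. We also write $e$ for the class of the cocycle $c\mapsto e$. Let $\mathsf H_e$ and $\mathsf C_e$ be the kernel and cokernel of
\[
\mathsf H\longrightarrow H^1(\bR,\bar\bT)/\Lb e .
\]

\begin{lem}\label{lem:ES}
Suppose that $\bar z(e)\neq0$, and that $\loc_\infty\bar z_\ell(e)\in\Lb[\Delta_\ell]e$ for all $\ell$. Then $\mathsf C_e$ and $\bar Y$ are finite.
\end{lem}

\begin{proof}
Suppose not. By Poitou--Tate duality there is a non-torsion class $s\in H^1(G_S,{\rm Hom}(\bar\bT,\Lb))$ that is trivial at the primes of $S$ and orthogonal to $e$ at $\infty$. Fix cocycles $s$ and $\bar z$ representing it and $\bar z(e)$.

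Write $\bF[\Delta_\ell]=\bF[\varepsilon]$, where $1+\varepsilon$ generates $\Delta_\ell$. Represent $\bar z_\ell(e)$ by $P_\ell\bar z+\varepsilon y$. Then $y$ is a cocycle modulo $P_\ell$, orthogonal to $s$ at $\infty$. Let $\sigma$ generate tame inertia at $\ell$, and let $\phi$ be a Frobenius element fixing $\sqrt\ell$. Evaluating our cocycle on $\phi\sigma=\sigma^\ell\phi$ gives $(\phi-1)y(\sigma)=P_\ell\bar z(\phi)$. In $\Lb$, the element $P_\ell$ is a unit times $\det(\phi-1)\neq0$. So $y(\sigma)$ is a unit times $\adj(\phi-1)\bar z(\phi)$. Global reciprocity for $y\cup s$ now gives
\[
\langle\adj(\phi-1)\bar z(\phi),s(\phi)\rangle\equiv0\pmod{\det(\phi-1)}.
\]
By Chebotarev's theorem and continuity, the left side vanishes for every $\phi\in G_S$ that fixes $\mu_{2^\infty}$ and acts on $\rb$ as a given involution $\tau$. Let $\lambda$ be a linear form on $\rb$ with kernel $(\tau-1)\rb$. The vanishing says that $\lambda(\bar z(\phi))\,\lambda(s(\phi))=0$.

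These $\phi$ form a coset of a subgroup $G'$ with $G_S/G'={\rm im}(\rb)\times\bZ_2^\times$. The kernel of restriction to $G'$ is killed by $X$, so $\bar z$ and $s$ are nonzero homomorphisms on $G'$. Their images are stable under ${\rm im}(\rb)$ and $\Gamma$, so $\lambda\circ\bar z$ and $\lambda\circ s$ have infinite image. Thus $G'$ is covered by two cosets of closed subgroups of infinite index, which is absurd.
\end{proof}

\subsection{Congruences}

\begin{prop}\label{prop:cong}
\begin{enumerate}
\item For all $f\in\cF$ we have $u_f^\pm\in\Lambda$ and $\mu(u_f^\pm)=0$. In particular, $u_f^\pm$ is independent of $S$.
\item Suppose that $u_g^+$ and $u_{g\otimes\chi}^+$ are units for one $g\in\cF$ and one odd quadratic character $\chi$ of odd conductor. Then $u_f^\pm$ is a unit for all $f\in\cF$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By \eqref{eq:ERL} and Lemma~\ref{lem:MS}, $z_f^+$ is not divisible by $\varpi$, so $\bar z(e_f^+)\neq0$. Applying this to $f\otimes\chi_{-3}$ gives $\bar z(e_f^-)\neq0$. A cocycle with values in $T_{f,\pm}\otimes\Lambda[\Delta_\ell]$ sends $c$ to a multiple of $\gamma^\pm$. So Lemma~\ref{lem:ES} applies to $e=e_f^\pm$.

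Write $Y=Y_f^\pm$. Multiplication by $\varpi$, the snake lemma and the isomorphism $H^3(G_S,\cdot)\simeq H^3(\bR,\cdot)$ give exact sequences
\[
0\to H^1(G_S,\bT_{f,\pm})/\varpi\to\mathsf H_e\to Y[\varpi]\to0,\qquad
0\to\mathsf C_e\to Y/\varpi\to\bar Y\to0 .
\]
Hence $\mu(Y)=0$, and (1) follows.

(2) Enlarge $S$ so that $f$, $g$ and $\chi$ are unramified outside it. The two sequences above give
\begin{equation}\label{eq:lambda}
\lambda(u_f^\pm)=\dim_\bF\mathsf H_e/\Lb\bar z(e)-\dim_\bF\mathsf C_e-\dim_\bF\bar Y-\lambda(h).
\end{equation}
So $\lambda(u_f^\pm)$ depends only on the line $\bF e_f^\pm$. By assumption it vanishes for both lines $\bF e_g^\pm$.

Suppose first that some $\alpha\in\mathcal E$ commutes with $c$ and is not scalar modulo $\fm$. This includes the case $\rb(c)\neq1$. For every $f$, the eigenlines of $c$ on $V_f$ are those of $\alpha$. So $\{\bF e_f^+,\bF e_f^-\}$ is the set of eigenlines of $\alpha\bmod\fm$. It does not depend on $f$, and we are done.

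Otherwise $\rb(c)=1$. By \eqref{eq:commute}, the local hypothesis of Lemma~\ref{lem:ES} then holds for all $e\in\bar\bT$, and $\loc_\infty\bar z(e)=\beta e$ for some $\beta\in\Lb$. By the proof of (1), $\loc_\infty:\mathsf H\to\bar\bT$ is a nonzero map of free modules of rank two. Let $j:\bar\bT\to\mathsf H$ be its adjugate with respect to some bases. For $e=e_f^\pm$, the element $j(e)$ lies in $\mathsf H_e$ and $\dim\mathsf H_e/\Lb j(e)=\dim\mathsf C_e$. By \eqref{eq:lambda}, it suffices to show that the maps $\bar z$ and $j$ are proportional over ${\rm Frac}\,\Lb$.

This is clear if $\loc_\infty$ is injective. If it has rank one, then $\beta=0$, so both maps take values in the line $\ker\loc_\infty$. Let $e_0$ span the saturation of the image of $\loc_\infty$. Then $j(e_0)=0$. Also $\mathsf C_{e_0}$ is infinite, so $\bar z(e_0)=0$ by Lemma~\ref{lem:ES}. Thus the two maps are again proportional.
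\end{proof}

\section{Toric periods modulo $2$}\label{sec:def}

In this section we assume \eqref{H}, and that $\rb$ is not induced from an imaginary quadratic field. So we are in one of two cases:
\begin{itemize}
\item{} the \emph{dihedral} case: $K_0$ is real and $\rb(c)=1$;
\item{} the \emph{non-solvable} case: the image is ${\rm SL}_2(\bF_0)$ and $\rb(c)\neq1$.
\end{itemize}

\subsection{Auxiliary primes}

Let $U=\ad^0\rb/\bF$. It is the Frobenius twist of $\rb$, and is self-dual by the determinant pairing. Let $\kappa\in H^1(\bQ,\ad^0\rb)$ be the class of the extension $\ad\rb$ of $\bF$ by $\ad^0\rb$, and $\bar\kappa$ its image in $H^1(\bQ,U)$. Then
\begin{equation}\label{eq:kappa}
H^1({\rm im}(\rb),U)=\bF\bar\kappa .
\end{equation}
Indeed, both sides vanish in the dihedral case. In the non-solvable case the left side is a line \cite{Be}, and $\bar\kappa\neq0$ because $\kappa\neq0$ and the image is perfect.

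Let $Q$ be a square-free product of primes $q\nmid2N$ for which $\rb({\rm Frob}_q)$ has order $2$. For each finite place $v$ we define a subspace $\mathcal L_v\subset H^1(\bQ_v,U)$ equal to its own orthogonal complement.
\begin{itemize}
\item{} If $v\nmid2NQ$, it is the unramified subspace. If $v^2\mid N$, then $H^1(\bQ_v,U)=0$.
\item{} If $v\,\Vert\,NQ$, then $U$ is locally a non-split extension of $\bF$ by $\bF$, and $\mathcal L_v$ is the image of $H^1(\bQ_v,\bF)$. This is a line in a plane. For $v\mid Q$ it differs from the unramified line.
\item{} If $v=2$, then $\bar\kappa$ is locally trivial. Let $\mathcal L_2$ be a line containing the image of every class of $H^1(\bQ_2,\ad^0\rb)$ that maps into $\bF\xi_2$. The group ${\rm GL}_2(\bF_2)$ preserves the quadratic form $x^2+xy+y^2$, so the cup product on the plane $H^1(\bQ_2,U)$ is alternating and $\mathcal L_2$ is isotropic.
\end{itemize}
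Let $\Sel_Q$ be the resulting Selmer group, with no condition at $\infty$. Its dual Selmer group is the subgroup $\Sel_Q^0$ of classes trivial at $\infty$, and $\bar\kappa\in\Sel_Q^0$. By the Greenberg--Wiles formula \cite[\S2.3]{DDT}, $\Sel_Q^0$ has codimension $1$ in the dihedral case. It equals $\Sel_Q$ in the non-solvable case.

\begin{prop}\label{prop:Q}
One can choose $Q$, with an odd number of prime factors, so that $\dim\Sel_Q=1$ and $\bigl(\frac{q}{q'}\bigr)=1$ for all distinct primes $q,q'\mid Q$.
\end{prop}

\begin{proof}
We add primes one at a time. Each new prime will split in $\bQ(\sqrt{q'})$ for the earlier $q'$, and all but the last will be $\equiv1\bmod4$. This ensures the condition on residue symbols.

Let $x\in\Sel_Q$ lie outside $\bF\bar\kappa$. By \eqref{eq:kappa}, $x$ is nonzero over the field generated by $\rb$, $\sqrt{-1}$ and the $\sqrt{q'}$, so its values there span $U$. By Chebotarev's theorem there is a new prime $q\equiv1\bmod4$ as above with $\loc_qx\neq0$.

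If $x\in\Sel_Q^0$, reciprocity with $x$ shows that every class in $\Sel_{Qq}$ is trivial at $q$. Hence $\Sel_{Qq}^0\subsetneq\Sel_Q^0$. Repeating this, we reach $\Sel_Q^0=\bF\bar\kappa$, that is, $\dim\Sel_Q=1$. It remains to show that one more prime can be added without losing this property.

In the dihedral case, choose $q$ as above for a generator $x$ of $\Sel_Q$. Reciprocity gives $\Sel_{Qq}^0\subset\Sel_Q^0=0$.

In the non-solvable case we use a quadratic refinement of the cup product. Put $W=W_2(\bF)$. The module $U$ lifts to a free $W$-module $\tilde U$ with cyclotomic determinant (cf.\ \cite{Kh}). Indeed, the obstruction can be tested over the odd degree field fixed by a Sylow $2$-subgroup, where $U$ is an extension of $\bF$ by $\bF(1)$ and lifts by Kummer theory. Give $\tilde U\times W(1)$ the group law $(u,z)(u',z')=(u+u',z+z'+\langle u,u'\rangle)$, and divide by the central subgroup $2\tilde U\times0$. The result is a Galois equivariant central extension of $U$ by $W(1)$. Its connecting maps $\mathsf q_v:H^1(\bQ_v,U)\to W$ satisfy (see \cite[\S2]{PR})
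\[
\mathsf q_v(x+x')=\mathsf q_v(x)+\mathsf q_v(x')+2\langle x,x'\rangle_v,\qquad\mathsf q_v(\lambda x)=[\lambda]^2\mathsf q_v(x),
\]
and they sum to zero on global classes. So on $\mathcal L_v$ we have $\mathsf q_v(x)=2\langle y_v,x\rangle_v^2$ for local classes $y_v$, almost all zero. Since $\sum_v\langle y_v,\cdot\rangle_v$ vanishes on $\Sel_Q$, Poitou--Tate duality lets us take all $y_v$ to come from one global class $y$.

Let $q$ be a new prime at which $\tilde U$ and $y$ are unramified. Let $\phi$ be its Frobenius, $e\in U$ a nonzero vector fixed by $\phi$, and $\tilde e$ a lift. The line $\mathcal L_q$ is spanned by $\psi e$, with $\psi$ a ramified quadratic character. In the extension, $(\tilde e,0)$ has order $2$, and $\phi$ multiplies it by the central element $\langle\tilde e,\phi\tilde e\rangle$. So $\mathsf q_q(\psi e)=\langle\tilde e,\phi\tilde e\rangle$. If a class of $\Sel_{Qq}$ is nontrivial at $q$, reciprocity therefore gives
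\begin{equation}\label{eq:spin}
\langle\tilde e,\phi\tilde e\rangle=2\langle y(\phi),e\rangle^2 .
\end{equation}
It suffices to find a $\phi\in G_\bQ$, fixing the $\sqrt{q'}$ and of order $2$ on $U$, for which \eqref{eq:spin} fails. Take $\sigma$ acting trivially on $U$ and on the $\sqrt{q'}$, but not on $\sqrt{-1}$. It acts on $\tilde U$ as $1+2\alpha$ with $\tr\alpha=1$. If \eqref{eq:spin} held for both $\phi$ and $\sigma\phi$ in all cases, then $\langle e,\alpha e\rangle=\langle y(\sigma),e\rangle^2$ for every $e\in\bF_0^2$. The right side is additive in $e$. The left side is not, because $\tr\alpha\neq0$.
\end{proof}

Fix such a $Q$. Let $r$ and $s$ be the numbers of primes dividing $Q$ and $N$.

\subsection{Level raising}

Let $B$ be a definite quaternion algebra over $\bQ$ and $G=B^\times/\bQ^\times$. Let $\cK\subset G(\mathbf A_{\rm f})$ be compact open. Let $\cK'\subset\cK$ be an open normal subgroup whose conjugates meet $G(\bQ)$ trivially, and put $\mathcal X=G(\bQ)\backslash G(\mathbf A_{\rm f})/\cK'$. Let $\cS$ be the localization of $\cO[\mathcal X]$ at the system of Hecke eigenvalues of $\rb$, away from finitely many primes.

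\begin{lem}\label{lem:proj}
The module $\cS$ is projective over $\cO[\cK/\cK']$.
\end{lem}

\begin{proof}
Over a Sylow $2$-subgroup, $\cS$ is a summand of a permutation module, hence is itself a permutation module. So it suffices to show that $\hat H^0(\langle w\rangle,\cS)=0$ for each involution $w$. The group $\hat H^0(\langle w\rangle,\cO[\mathcal X])$ is generated by the points $x=[g]$ fixed by $w$. For such a point there is an involution $\gamma\in G(\bQ)\cap gw\cK'g^{-1}$, and $\gamma$ generates an imaginary quadratic field. Since $\rb$ is not induced from this field, there is a large inert prime $\ell$ with $\tr\rb({\rm Frob}_\ell)\neq0$. Now $w$ permutes the terms of $T(\ell)x$ as $\gamma$ permutes $\mathbf P^1(\bF_\ell)$, that is, without fixed points. So $T(\ell)x\in(1+w)\cO[\mathcal X]$, and the class of $x$ vanishes after localization.
\end{proof}

Consequently $\tau\mapsto\cS(\tau):=(\cS\otimes\tau)^{\cK}$ is exact. Every element of $\cS^{\cK}$ is a norm from $\cS$, and the pairing
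\[
\langle\varphi,\psi\rangle=[\cK:\cK']^{-1}\sum_{x\in\mathcal X}\varphi(x)\psi(x)
\]
is perfect on $\cS^\cK$. Likewise $\cS(\tau)$ is self-dual when $\tau$ is.

\begin{lem}\label{lem:raise}
The set $\cF$ contains a newform of level $NQ$.
\end{lem}

\begin{proof}
It contains a form of level $N$, by \cite[Thm.~1.2]{KW} and Carayol's lemma \cite{Ca}; the latter applies because $\rb$ is not induced from $\bQ(\sqrt{-1})$. By Ribet \cite{Ri} it then contains one of level $Nq_1$, for a prime $q_1\mid Q$. Take $B$ of discriminant $q_1$, and $\cK$ given by an Eichler order of level $N$. Then $\cS(\bF)\neq0$.

For $q\mid Q/q_1$, let $\tau_q$ be the representation of ${\rm PGL}_2(\bF_q)$ on the functions $\mathbf P^1(\bF_q)\to\bF$ of sum zero, modulo constants. Suppose that $\cS(\tau)\neq0$, where $\tau$ is a tensor product of some of these, and let $q$ be another prime. The degeneracy map
\[
\cS(\tau)^2\longrightarrow\cS(\tau\otimes\bF[\mathbf P^1(\bF_q)])
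\]
is injective, since by strong approximation a function invariant under ${\rm SL}_2(\bQ_q)$ is Eisenstein. Its composite with its adjoint is $\mat{q+1}{T(q)}{T(q)}{q+1}$, which is nilpotent. So it is not surjective, and $\cS(\tau\otimes\tau_q)\neq0$ by exactness.

Thus $\dim\cS(\bigotimes_q\tau_q)>0$. By projectivity, this dimension is the multiplicity of the virtual representation $\bigotimes_q({\rm St}_q-1)$ in $\cS\otimes L$. That multiplicity counts the forms that are new at every $q$.
\end{proof}

From now on $B$ has discriminant $Q$, and $\cK_0$ is given by an Eichler order of level $N$. Let $W_N$ and $W_Q$ be the groups generated by the Atkin--Lehner involutions at the primes of $N$ and of $Q$. Put $\cK_1=\cK_0W_Q$ and $M=\cS^{\cK_1}$, with its perfect pairing. By the two lemmas, $\cS^{\cK_0}$ is nonzero and free over $\cO[W_N\times W_Q]$. So $M$ is nonzero and free over $\cO[W_N]$. By the Jacquet--Langlands correspondence, $M\otimes L$ is the sum of one line for each $g\in\cF$ of level $NQ$ with $a_q(g)=1$ for all $q\mid Q$. Let $\varphi_g$ generate the intersection of this line with $M$.

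\subsection{The Hecke algebra}

Now take $\TT$ and $H$ at level $NQ$. There is only one maximal ideal above $\rb$, and $\TT$ is reduced by \cite{CE}. All its forms are new at $N$, so the Atkin--Lehner operators $w_\ell$ for $\ell\mid N$ commute with $\TT$. They preserve $S_2(\Gamma_0(NQ),\cO)_\fm={\rm Hom}(\TT,\cO)$, so they lie in $\TT$. Hence
\[
R:=\TT/(U_q-1:q\mid Q)
\]
is an $\cO[W_N]$-algebra acting on $M$.

For $v\,\Vert\,NQ$, the group $G_{\bQ_v}$ acts on $H$ by upper triangular matrices in a suitable basis. The diagonal characters are unramified, and Frobenius acts on the quotient by $U_v$. For the stable line, take the image of $\sigma_v-1$ if $v\mid N$ and of ${\rm Frob}_v-U_v$ if $v\mid Q$, where $\sigma_v$ generates tame inertia. These matrices have determinant zero and are nonzero modulo $\fm$, and stability can be checked on eigenforms. For $q\mid Q$ write $\sigma_q=\mat{1}{n_q}{0}{1}$. Checking on eigenforms again, we have
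\begin{equation}\label{eq:nq}
n_q(U_q^2-1)=0\quad\text{in }\TT.
\end{equation}

\begin{lem}\label{lem:tangent}
The ring $\bar R=R/\varpi$ has embedding dimension at most $s$. It is spanned over $\bF$ by the $T(n)$, for $n$ running through the large primes in any given class of $(\bZ/8Q)^\times$.
\end{lem}

\begin{proof}
A tangent vector $\bar R\to\bF[\varepsilon]$ gives a deformation of $\rb$ with trivial determinant, hence a class $\xi\in H^1(\bQ,\ad^0\rb)/\bF\kappa$. The class determines the vector. Indeed, the good $T(\ell)$ are traces. The operator $U_\ell$ is $0$ if $\ell^2\mid N$, and is Frobenius on the inertia coinvariants if $\ell\,\Vert\,N$. Finally $T(2)$ is determined by \eqref{eq:H}, because $\xi_2\neq0$.

By the local descriptions of $H$, the image of $\xi$ in $H^1(\bQ,U)/\bF\bar\kappa$ lies in $\Sel_Q/\bF\bar\kappa$. If this image vanishes, the deformation is $(1+\varepsilon\chi)\rb$ for some $\chi:G_\bQ\to\bF$. We claim that any such $\chi$ is unramified at the primes not dividing $N$. At $q\mid Q$ this holds because inertia has diagonal entries $1$. At $2$ the deformation is trivial by Lemma~\ref{lem:local}(2), so $\chi\cdot\tr\rb=0$ on $G_{\bQ_2}$; and inertia is generated by elements with $\tr\rb\neq0$.

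These characters form a space of dimension $s$. In the dihedral case, the character of $K_0$ gives the trivial deformation. The embedding dimension is therefore at most $(s-1)+1$ in the dihedral case, and at most $s+0$ in the non-solvable case.

The $\bF$-span of the image of $G_{\bQ(\mu_{8Q})}$ in $M_2(\bar R)$ surjects onto $M_2(\bF)$. So it is conjugate to $M_2(R')$ for a subalgebra $R'$. If $R'\neq\bar R$, some nonzero tangent vector gives a deformation that is trivial over $\bQ(\mu_{8Q})$. It is then a twist by a nonzero $\chi$ of conductor dividing $8Q$, which we have excluded. So every coset of $G_{\bQ(\mu_{8Q})}$ spans $M_2(\bar R)$. Now take traces and apply Chebotarev's theorem.
\end{proof}

\begin{rem}\label{rem:H}
If \eqref{H} fails, then $\dim\Sel_Q\geq2$ for every $Q$, and the argument gives at best the bound $s+1$. This is too weak for the next step.
\end{rem}

We use Brochard's theorem \cite[Thm.~1.1]{Br} in the following form. Let $A\to A'$ be a local map of Artin local rings with ${\rm edim}\,A'\leq{\rm edim}\,A$. Suppose that some nonzero finite $A'$-module is free of finite rank over $A$. Then this module is free over $A'$, the ring $A'$ is flat over $A$, and $A'/\fm_AA'$ is a complete intersection.

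\begin{prop}\label{prop:R}
The ring $R$ is a reduced complete intersection, free over $\cO[W_N]$, and $M$ is free of rank one over $R$. There exist $\varphi_1\in M/\varpi$ and a large prime $n$ such that:
\begin{enumerate}
\item $\sum_{w\in W_N}w\varphi_1$ spans the socle of $M/\varpi$;
\item $\langle\varphi_1,T(n)\varphi_1\rangle\neq0$;
\item $n\equiv-Q\bmod8$ and $n\equiv-1\bmod Q$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Brochard's theorem to $\bF[W_N]\to\bar R$ and $M/\varpi$. Since $M$ is $\cO$-free, it is free over $R$. So $R$ is $\cO$-flat and reduced, and the rank is one by multiplicity one.

Choose a surjection $\bF[[x_1,\dots,x_s]]\to\bar R$. Let $y_i$ lift $w_i-1$, where $w_1,\dots,w_s$ generate $W_N$. By flatness and the statement about the fibre, the kernel of $\bF[W_N][[x]]\to\bar R$ is generated by $s$ elements. It contains the elements $w_i-1-y_i$. These are independent modulo the square of the maximal ideal, so they generate it. Thus
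\[
\bar R=\bF[[x_1,\dots,x_s]]/(y_1^2,\dots,y_s^2).
\]

Write $y_i=\sum_ja_{ij}x_j$ and $d=\det(a_{ij})$. In characteristic $2$ we have two expressions
\[
y_i^2=\sum_j(y_ia_{ij})x_j=\sum_j(a_{ij}^2x_j)x_j .
\]
The determinant of any such expression spans the socle of a complete intersection. So both $d\prod y_i$ and $d^2\prod x_j$ span the socle of $\bar R$. Identify $M/\varpi$ with $\bar R$ and take $\varphi_1=d$. This gives (1). The ring $R$ acts by self-adjoint operators and the pairing is perfect, so $\langle\varphi_1,(\prod x_j)\varphi_1\rangle\neq0$. Lemma~\ref{lem:tangent} now supplies $n$.
\end{proof}

\subsection{The fixed point formula}

Put $K=\bQ(\sqrt{-nQ})$. The prime $2$ splits in $K$. By genus theory, the primes above $Q$ generate a subgroup $\mathcal C\subset{\rm Pic}(\cO_K)$ of order $2^r$. Let $w_N=w_1\cdots w_s$, and let $\cF^\pm$ be the set of forms $g$ occurring in $M$ with $w_N\varphi_g=\pm\varphi_g$. The sets $\cF^+$ and $\cF^-$ have the same nonzero cardinality, since $M$ is free over $\cO[W_N]$.

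\begin{prop}\label{prop:period}
Every prime dividing $N$ splits in $K$. Let $g_0\in G(\mathbf A_{\rm f})$ give a Gross point of conductor one for $K$, and put $P(\varphi)=\sum_{t\in{\rm Pic}(\cO_K)/\mathcal C}\varphi(tg_0)$ for $\varphi\in M$. Then $\ord P(\varphi_g)=1$ for all $g\in\cF^+$.
\end{prop}

\begin{proof}
Let $\Xi=\Xi^{-1}$ be the $\cK_1$-double coset defining $T(n)$. Write $\varphi\in M$ as the norm of some $\varphi'\in\cS$. Then
\[
\langle\varphi,T(n)\varphi\rangle=\sum_{x,y\in\mathcal X}k(x,y)\varphi'(x)\varphi'(y),\qquad k(x,y)=\#\bigl(G(\bQ)\cap x\Xi y^{-1}\bigr).
\]
The kernel $k$ is symmetric. Inversion shows that $k(x,x)$ has the parity of the number $i(x)$ of involutions in $G(\bQ)\cap x\Xi x^{-1}$. Hence
\begin{equation}\label{eq:smith}
\langle\varphi,T(n)\varphi\rangle\equiv Z(\varphi)^2\pmod2,\qquad Z(\varphi):=\sum_{x}i(x)\varphi'(x)=\langle\varphi,i\rangle .
\end{equation}

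We compute $Z$ by unfolding. An involution counted by $i$ is represented by a pure quaternion of norm $nd$, with $d\mid Q$. A prime dividing $Q/d$ would split in $\bQ(\sqrt{-nd})$, by our choice of $Q$ and $n$. This is impossible in $B$, so $d=Q$. There is thus a single conjugacy class, that of $\gamma=\sqrt{-nQ}$. Its centralizer contains $K^\times/\bQ^\times$ with index $2$. So $2Z(\varphi)$ is the sum of $\varphi$ over the $K^\times/\bQ^\times$-orbits in
\[
\mathcal Y=\{x\in G(\mathbf A_{\rm f})/\cK_1:x^{-1}\gamma x\in\Xi\},
\]
each weighted by the inverse order of its stabilizer. The local factors of $\mathcal Y$ can be read off from the Bruhat--Tits trees.
\begin{itemize}
\item{} At $q\mid Q$ there is one point.
\item{} At $v\nmid2NQ$ there is one orbit $K_v^\times/\bQ_v^\times\cO_{K,v}^\times$. For $v=n$ it consists of the ends of the edge that $\gamma$ reverses.
\item{} At $\ell\mid N$ we get the oriented paths of length $\ord_\ell N$ fixed by $\gamma$. They exist only if $\ell$ splits. They then form two orbits of the previous kind, exchanged by $w_\ell$.
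\item{} At $2$ we get the vertices within distance one of the apartment of $K_2^\times$. Summing $\varphi$ over them amounts to summing $(T(2)-1)\varphi$ over the apartment.
\end{itemize}
By \eqref{eq:smith} and Proposition~\ref{prop:R}, $Z(\varphi_1)\neq0$ in $\bF$. So all $\ell\mid N$ split. The stabilizers are trivial, because $\#\mathcal C=2^r$ and $\cO_K^\times=\{\pm1\}$. Therefore
\[
Z(\varphi)=\frac12\sum_{w\in W_N}P\bigl(w(T(2)-1)\varphi\bigr).
\]
An element of $G(\bQ)$ inducing the conjugation of $K$ reverses the apartments at all $\ell\mid N$. So $P\circ w_N=P$.

Let $g\in\cF^+$, with $W_N$ acting on $\varphi_g$ through the character $\eta$. By freeness, $\varphi_g=\sum_w\eta(w)w\varphi$ for some $\varphi\in M$. The reduction of $\varphi_g$ spans the socle. So $\varphi$ is a unit multiple of $\varphi_1$ modulo $\varpi$ and the augmentation ideal of $W_N$. As $Z$ is $W_N$-invariant, $Z(\varphi)$ is a unit. Finally,
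\[
\frac{a_2(g)-1}2\,P(\varphi_g)=\sum_{w\in W_N/\langle w_N\rangle}\eta(w)P\bigl(w(T(2)-1)\varphi\bigr)\equiv Z(\varphi)\pmod 2.\qedhere
\]
\end{proof}

Write $g_K\in\cF$ for the twist of $g$ by the character of $K$.

\begin{prop}\label{prop:upper}
For all $g\in\cF^+$ we have
\[
\ord L^\flat(g)(0)+\ord L^\flat(g_K)(0)+\ord\fc_g\leq2+\sum_{q\mid Q}\ord(2n_q(g)).
\]
\end{prop}

\begin{proof}
We apply the explicit Waldspurger formula of Cai--Shu--Tian \cite[Thm.~1.2]{CST}. With $(g,g)=\int_{\Gamma_0(NQ)\backslash\mathfrak H}|g|^2dx\,dy$, it reads
\[
L(g,1)L(g_K,1)=2^{-r}\,\frac{8\pi^2(g,g)}{\sqrt{nQ}}\cdot\frac{(2^rP(\varphi_g))^2}{2^r\langle\varphi_g,\varphi_g\rangle}.
\]
Here $2^rP(\varphi_g)$ is the sum over the full class group, and $2^r\langle\ ,\ \rangle$ is the pairing at level $\cK_0$.

Let $m_g$ be the cup product of a basis of the $g$-eigenspace $T_g^*\subset H^1(X_0(NQ),\cO)$. Computing $\int\omega_g\wedge\bar\omega_g$ gives $8\pi^2(g,g)=2\Omega_g^+\Omega_g^-(\delta^+\cup\delta^-)$ up to a unit, and $\ord(\delta^+\cup\delta^-)=\ord m_g+1-\ord\fc_g$. By Proposition~\ref{prop:period},
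\begin{equation}\label{eq:Lval}
\ord\Bigl(\frac{L(g,1)}{2\Omega_g^+}\cdot\frac{L(g_K,1)}{2\Omega_g^-}\Bigr)+\ord\fc_g=2+\ord m_g-\ord\langle\varphi_g,\varphi_g\rangle .
\end{equation}
The even modular symbols of $g_K$ are integral with respect to $\Omega_g^-$, by the twisting formula for a character of odd conductor. With respect to $\Omega_{g_K}^+$, the element $\theta(g_K)$ is primitive by Lemma~\ref{lem:MS}. So, by \eqref{eq:interp}, the left side of the proposition is at most the left side of \eqref{eq:Lval}.

It remains to bound $m_g$. Let $\pp=\ker(g:\TT\to\cO)$, and let $\pp_R$ be its image in $R$. By Poincar\'e duality, $H^1(X_0(NQ),\cO)$ projects onto $m_g^{-1}T_g^*$. So $m_g$ divides $g({\rm Ann}\,\pp)$. This ideal contains the Fitting ideal of $\pp/\pp^2$, whence $\ord m_g\leq\len\pp/\pp^2$. The kernel of $\pp/\pp^2\to\pp_R/\pp_R^2$ is generated by the $U_q-1$, and the class of $U_q-1$ is killed by $2n_q(g)$ by \eqref{eq:nq}. Since $R$ is a complete intersection and $M\simeq R$ is self-dual, $\len\pp_R/\pp_R^2=\ord\langle\varphi_g,\varphi_g\rangle$; see \cite[\S5]{DDT}. Thus
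\[
\ord m_g\leq\ord\langle\varphi_g,\varphi_g\rangle+\sum_{q\mid Q}\ord(2n_q(g)).\qedhere
\]
\end{proof}

\section{Main results}\label{sec:main}

\subsection{Forms of root number $-1$}

We need the following case of the parity conjecture at $p=2$. The method, deformation along the anticyclotomic line, is Nekov\'a\v r's.

\begin{lem}\label{lem:parity}
If $g\in\cF$ has root number $-1$ and does not have CM, then $H^1_f(\bQ,V_g)\neq0$.
\end{lem}

\begin{proof}
Suppose that the group vanishes. By \cite{FH} there is an imaginary quadratic field $K'$, split at all primes dividing $2N_g$, with $L(g_{K'},1)\neq0$. Then $H^1_f(K',V_g)=0$ by \cite[Thm.~14.2]{Ka}.

Let $\chi$ vary in the family of characters of the anticyclotomic $\bZ_2$-extension of $K'$. The representations $V_\chi=V_g\otimes{\rm Ind}_{K'}^\bQ\chi$ are symplectic. Let $S$ be the set of primes where they may ramify. At $\chi=1$, the group $H^2(G_S,V_\chi)$ vanishes, and so does all local cohomology at the odd primes of $S$. Hence this holds on a connected Zariski open set containing $1$.

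Over this set, $H^1(\bQ_2,V_\chi)$ is a vector bundle of rank $4$ with a nondegenerate symmetric form. Both $H^1(G_S,V_\chi)$ and $H^1(K'_\pp,V_g\otimes\chi)$, for a prime $\pp\mid2$, are Lagrangian subbundles. So the parity of the dimension of their intersection is constant. For $\chi$ of finite order, $H^1_f(\bQ_2,V_\chi)$ is a third Lagrangian, which meets the second in a line. It follows that the parity of $\dim H^1_f(K',V_g\otimes\chi)$ is constant. Thus this dimension is even for almost all $\chi$ of finite order.

But by Cornut--Vatsal \cite{CV}, the $\chi$-component of a Heegner point is non-torsion for infinitely many such $\chi$. For these the dimension is $1$ by \cite[Thm.~3.2]{Ne}, a contradiction.
\end{proof}

\subsection{The main conjectures}

For $g\in\cF$ unramified outside $S$, let $C(g)$ be the mapping fibre of $\Col^\flat:R\Gamma(G_S,\bT_g)\to\Lambda[-1]$. Let $\mathcal Z(g)$ be the kernel of the surjection $H^2(C(g))\to H^2(\bR,\bT_g)\simeq\Lambda/\fc_g$. It is an extension of $Y_g^+$ by $\Lambda/\Col^\flat H^1(G_S,\bT_g)$. By Theorem~B, \eqref{eq:ERL} and \eqref{eq:u},
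\begin{equation}\label{eq:Z}
\Char\mathcal Z(g)=\bigl(P_S(g)L^\flat(g)/u_g^+\bigr).
\end{equation}

\begin{thm}\label{thm:base}
In the situation of \S\ref{sec:def}, $u_g^+$ and $u_{g_K}^+$ are units for all $g\in\cF^+$.
\end{thm}

\begin{proof}
Let $S$ be the set of primes dividing $6nNQ$, and put $H_R=H\otimes_\TT R$. Let $C_K$ be the mapping fibre of
\[
R\Gamma(G_{K,S},H_R\otimes\Lambda)\longrightarrow\Lambda_R^2[-1],
\]
given by $\Col^\flat$ at the two primes above $2$. The field $K$ has no real place, and $H^0(K,\rb)=0$. So, by the Euler characteristic formula, $C_K$ is represented by a square matrix over $\Lambda_R$ in degrees $1$ and $2$. Let $D\in\Lambda_R$ be its determinant, and $D_g\in\Lambda$ the specialization at $g$.

Let $v$ run through the places of $K$ above the odd primes of $S$. For $v\nmid Q$, let $\epsilon_v\in R$ be the inverse Euler factor at $v$ of $L(g/K,1)$, as $g$ varies. For $v\mid q\mid Q$, let $\epsilon_v=2n_q(1-q^{-1})$, which is $2n_q$ times that factor. No $\epsilon_v(g)$ vanishes.

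\emph{Upper bound.} Let $g\in\cF^+$. The sequence $0\to T_{g_K}\to{\rm Ind}_K^\bQ T_g\to T_g\to0$ gives an exact sequence
\[
H^2(C(g_K))\longrightarrow H^2(C_K\otimes_g\cO)\longrightarrow\mathcal Z(g).
\]
The last map lands in $\mathcal Z(g)$ because the induced module has no higher cohomology over $\bR$. So $D_g$ divides $\fc_g\Char\mathcal Z(g)\Char\mathcal Z(g_K)$. By \eqref{eq:Z} and Proposition~\ref{prop:upper},
\begin{equation}\label{eq:up}
\ord D_g(0)+\ord u_g^+(0)+\ord u_{g_K}^+(0)\leq2+\sum_v\ord\epsilon_v(g).
\end{equation}

\emph{Lower bound.} The $R$-module $\mathcal N=H^2(C_K)/X$ is the cokernel of a square matrix with determinant $D(0)$. By Poitou--Tate duality it surjects onto the sum of the modules $H^2(K_v,H_R)=H_R(-1)_{G_{K_v}}$. Each of these has a quotient $\mathcal N_v$ that is the cokernel of a square matrix with determinant $\epsilon_v$. For $v\nmid Q$ this is clear from the description of $H$. For $v\mid q$, inertia of $K_v$ acts through $\mat{1}{2n_q}{0}{1}$, and Frobenius acts as $\mat{q}{x}{0}{1}$ with $x$ a unit. The coinvariants are therefore $R/2n_q(q-1)$.

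Let $\mathcal N'=\ker(\mathcal N\to\bigoplus_v\mathcal N_v)$ and $R^\pm=R/(w_N\mp1)$. The ring $R^\pm$ is reduced and $\cO$-flat, with set of points $\cF^\pm$. Since $\epsilon_v$ is not a zero divisor in it, ${\rm Tor}_1^R(\mathcal N_v,R^\pm)=0$. Hence
\begin{equation}\label{eq:len}
\len(\mathcal N'\otimes R^+)=\sum_{g\in\cF^+}\Bigl(\ord D_g(0)-\sum_v\ord\epsilon_v(g)\Bigr).
\end{equation}

A form $g\in\cF^-$ has root number $-1$, because $r$ is odd and all $a_q(g)=1$. The root number over $K$ is $+1$, so $g_K$ also has root number $-1$. Neither has CM, since $g$ is special at the primes of $Q$. By Lemma~\ref{lem:parity},
\[
\dim_L(\mathcal N'\otimes_gL)=\dim_LH^1(C_K/X\otimes_gL)=\dim_LH^1_f(K,V_g)\geq2 .
\]
So $\mathcal N'\otimes R^-$ has $\cO$-rank at least $2\,\#\cF^-=2\,\#\cF^+$. Since $R^+/2=R^-/2$, we get
\[
\len(\mathcal N'\otimes R^+)\geq\len(\mathcal N'\otimes R^-/2)\geq2\,\#\cF^+ .
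\]
Compare this with \eqref{eq:len} and the sum of \eqref{eq:up} over $\cF^+$. We find $\sum_g\ord\bigl(u_g^+(0)u_{g_K}^+(0)\bigr)\leq0$. All these power series lie in $\Lambda$, so they are units.
\end{proof}

\begin{proof}[Proof of Theorem~A]
We first show that $u_f^\pm$ is a unit. If $\rb$ is not induced from an imaginary quadratic field, this follows from Theorem~\ref{thm:base} and Proposition~\ref{prop:cong}.

Suppose that $\rb={\rm Ind}_{K_0}^\bQ\bar\psi$ with $K_0$ imaginary. The discriminant of $K_0$ is odd, so there is a Hecke character $\psi_0$ of $K_0$ whose theta series has weight $2$, trivial character and odd level. One can take a canonical Hecke character, or the character of $X_0(27)$ if $K_0=\bQ(\sqrt{-3})$. Since $2$ is inert, this series is non-ordinary. By Lemma~\ref{lem:local}(1), after conjugating $\bar\psi$ if necessary, $\bar\psi/\bar\psi_0$ is unramified at $2$. It is also trivial on the id\`eles of $\bQ$. Multiplying $\psi_0$ by its Teichm\"uller lift gives a CM form $g\in\cF$. By \cite[Thm.~2.6]{BT1} and Proposition~\ref{prop:cong}(1), $u_g^+$ and $u_{g\otimes\chi_{-3}}^+$ are units. So Proposition~\ref{prop:cong}(2) applies again.

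This proves Kato's conjecture. Poitou--Tate duality and Theorem~B give an exact sequence
\[
0\to H^1(G_S,\bT_f)\to{\rm im}\,\Col^\bullet\to X^\bullet(f)\to Y_f^+\to\bigoplus_{\ell\in S,\ \ell\neq2}H^2(\bQ_\ell,\bT_f)\to0 .
\]
So $X^\bullet(f)$ is torsion. By \eqref{eq:ERL} and \eqref{eq:u},
\[
u_f^+\cdot\Char X^\bullet(f)\cdot\Char(\coker\Col^\bullet)=(L^\bullet(f)),
\]
and the theorem follows. The last identity does not use \eqref{H}. Together with Propositions~\ref{prop:image} and \ref{prop:cong}(1), it also gives Remark~\ref{rem:intro}.
\end{proof}

\subsection{The BSD formula}

\begin{proof}[Proof of Theorem~C]
Let $C'$ be the mapping fibre of $C(f)\oplus\bT_f^{c=1}\to R\Gamma(\bR,\bT_f)$. It is perfect, because cohomology with compact support is. Its reduction $C'_0$ modulo $X$ is the analogous complex for $T_f$. The cohomology of $C_0'$ lies in degrees $1$ and $2$, and $H^1(C'_0)$ is a lattice in $H^1_f(\bQ,V_f)$. So $C'$ is represented by a matrix in degrees $1$ and $2$.

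We have $H^1(C')=0$, and $H^2(C')$ is an extension of $\mathcal Z(f)$ by $H^1(\bR,\bT_f)\simeq\Lambda/\fc_f$. So the matrix is square. By \eqref{eq:Z} and Theorem~A, its determinant generates $\fc_fP_S(f)L^\flat(f)$. In view of \eqref{eq:interp}, $H^1_f(\bQ,V_f)$ vanishes if and only if $L(f,1)\neq0$. In that case Poitou--Tate duality gives
\[
\len H^2(C'_0)=\ord\fc_f+\len\Sel(\bQ,A_f)+\sum_{\ell\in S,\ \ell\neq2}\len H^0(\bQ_\ell,A_f).
\]
Since $\len H^0(\bQ_\ell,A_f)=\ord P_\ell(f)(0)+\len H^1_{\rm ur}(\bQ_\ell,A_f)$, the formula follows from \eqref{eq:interp}.
\end{proof}

\end{document}
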